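\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,amsthm,enumitem}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\ww}{\mathsf w}
\newcommand{\II}{\mathsf I}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title{Almost everywhere convergence of Walsh--Fourier series in $L(\log L)^\alpha$ for some $\alpha<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $\alpha<1$ such that the Walsh--Fourier series of every function in $L(\log L)^\alpha$ converges almost everywhere. Thus the critical power of the logarithm, which was known to lie in $[1/2,1]$, is strictly less than one. It follows that the partial sums of an integrable function are $o((\log n)^\alpha)$ almost everywhere, and that the weak type $(p,p)$ constant of the Walsh--Carleson operator is $O((p-1)^{-\alpha})$. The main new estimate concerns $2^m$ dyadic martingales that are the Fourier coefficients of a martingale of probability measures on $\FF^m$. The largest of their quadratic variations has mean $O(m^{1-c})$, whereas the union bound gives $O(m)$. The proof combines the polynomial Freiman--Ruzsa theorem with a multiscale sampling argument for random subspaces.
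\end{abstract}

\section{Introduction}\label{s1}
For $p>1$, the Fourier series of a function in $L_p$ converges almost everywhere. This is due to Carleson \cite{Carleson} and Hunt \cite{Hunt} for the trigonometric system, and to Billard \cite{Billard} and Sj\"olin \cite{Sjolin} for the Walsh system. For $p=1$ it fails in both systems; see \cite{Stein,Schipp} for Walsh series. One can try to restore convergence by thinning out the indices or by asking for slightly more than integrability. The first question was recently settled by Weisz, Xie and Yang \cite{WXY}, who described all subsequences of Walsh--Fourier partial sums that converge almost everywhere for every integrable function. We study the second one, for the full sequence.

Let $L(\log L)^\alpha$ be the class of functions $f$ on $[0,1)$ for which $|f|\log^\alpha(2+|f|)$ is integrable. On this scale the question takes the following form; see Konyagin's address \cite{K06} for its background.

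\begin{problem}\label{pr1.1}
Find the infimum $\alpha_*$ of the numbers $\alpha>0$ such that the Walsh--Fourier series of every $f\in L(\log L)^\alpha$ converges almost everywhere.
\end{problem}

Sj\"olin \cite{Sjolin} proved convergence in $L\log L\log\log L$ in 1969, so that $\alpha_*\leq1$. Antonov \cite{Antonov} reached $L\log L\log\log\log L$ for trigonometric series, and Sj\"olin and Soria \cite{SS} did the same for Walsh series. A recent preprint of OpenAI \cite{OpenAI} announces a proof of the classical $L\log L$ conjecture for trigonometric series. None of these results covers a class larger than $L\log L$. On the side of divergence, Bochkarev \cite{Bochkarev} found everywhere divergent Walsh--Fourier series in every class $\varphi(L)$ with $\varphi(u)=o(u\sqrt{\log u})$, so that $\alpha_*\geq1/2$. The trigonometric counterpart has just been obtained by Gabdullin \cite{Gabdullin}, who improved a theorem of Konyagin \cite{K00}. Lie \cite[Conjecture~1]{Lie} has conjectured that the trigonometric threshold is $L\sqrt{\log L}$.

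We show that $\alpha_*<1$ (Theorem~\ref{t3.1}). Hence $L\log L$ misses the true threshold for Walsh series by a power of the logarithm. The same saving appears in the Walsh versions of two old questions, which are recorded as open for trigonometric series in \cite{Masyutin}: Hardy's question whether the bound $o(\log n)$ for the partial sums of an integrable function is sharp, and Zygmund's question whether the Dini condition on the $L_1$ modulus of continuity can be weakened. We also improve Di Plinio's bound $O((p-1)^{-1})$ \cite{DP} for the weak type $(p,p)$ constant of the maximal partial sum operator. Our exponent is extremely close to one. We do not determine $\alpha_*$, and we prove nothing about trigonometric series.

The proof has three parts. First, the maximal partial sums of a function bounded by $2^m$ are controlled by a maximal square function over a group of frequencies whose dimension is not much larger than $m$. This reduction uses the standard selection of maximal tiles (see \cite{Thiele}), a martingale version of Chang's lemma \cite{Chang}, and the inequality of Chang, Wilson and Wolff \cite{CWW} in the manner of Grafakos, Honz\'ik and Seeger \cite{GHS}. Second, the theorem of Gowers, Green, Manners and Tao \cite{GGMT} turns the square function estimate into a problem on nearly orthogonal subspaces. The link between small doubling and biased inner products comes from the work on approximate duality \cite{BLR}; we also use the flattening method of Bourgain and Gamburd \cite{BG} and a variant of the density-restoring partitions of \cite{GPW}. Third, we solve the problem on subspaces by an iteration that gains a constant factor at each of about $\log m$ scales. This is the main new part. Its elementary step, that a few random samples nearly saturate a span, is familiar from matroid sampling \cite{Karger}.

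Here is the plan of the paper. Section~\ref{s2} gathers the tools. In Section~\ref{s3}, we state the results and derive the convergence theorem from an estimate for bounded functions. Section~\ref{s4} reduces that estimate to the square function estimate. In Section~\ref{s5}, we introduce matchings and state the proposition on subspaces. It is applied in Section~\ref{s6} and proved in Section~\ref{s7}. Section~\ref{s8} contains the consequences mentioned above.

Throughout, $\lambda$ is Lebesgue measure, $|I|$ is the length of an interval $I$, and $\langle f\rangle_I$ is the mean of $f$ over $I$. The total mass of a measure $\mu$ is $|\mu|$. The notation $X\lesssim Y$ means that $X\leq CY$, where $C$ is an absolute constant that may change from line to line. Functions are real-valued; the complex case follows by linearity.

\section{Preliminaries}\label{s2}
In this section, we recall the facts about martingales and small doubling that we use without proof. We then define a distance between decreasing sequences of subspaces and the cost of a random process.

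\subsection{The Walsh system and dyadic martingales}
For $x=\sum_{l\geq0}x_l2^{-l-1}\in[0,1)$ and $N=\sum_{l\geq0}N_l2^l$ with digits in $\{0,1\}$, the Walsh--Paley function is $w_N(x)\coloneqq(-1)^{\sum_lN_lx_l}$. We have $w_Nw_{N'}=w_{N\oplus N'}$, where $\oplus$ is digitwise addition modulo two, and we regard the nonnegative integers as a vector space over $\FF$. Put
\[
 s_N(f)\coloneqq\sum_{k<N}\widehat f(k)w_k,\qquad s_*(f)\coloneqq\sup_N|s_N(f)|.
\]
A dyadic interval of length $2^{-l}$ is said to have \emph{level} $l$, and $I_l(x)$ is the one containing $x$. Let $E_l(f)(x)\coloneqq\langle f\rangle_{I_l(x)}$ and $d_{l+1}\coloneqq E_{l+1}-E_l$. Then (see \cite{SWS} or \cite[Section~2]{WXY})
\begin{align}\label{e2.1}
 s_N(f)=w_N\sum_{l\geq0}N_l\,d_{l+1}(fw_N),\qquad |d_{l+1}(f)|=|E_l(fw_{2^l})|.
\end{align}

Let $(M_l)$ be a dyadic martingale on a dyadic interval $I$, let $\theta_l\in\{0,1\}$, and let $M^*$ be the largest modulus of a partial sum of $\sum_l\theta_l(M_{l+1}-M_l)$. The sub-Gaussian inequality \cite{CWW} states that
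\begin{align}\label{e2.2}
 \lambda\Bigl\{M^*>t,\ \sum_l|M_{l+1}-M_l|^2\leq v\Bigr\}\leq2|I|e^{-t^2/(2v)}.
\end{align}
If $|M_l|\leq\sigma$ for all $l$, then the John--Nirenberg inequality gives
\begin{align}\label{e2.3}
 \lambda\{M^*>t\}\lesssim|I|e^{-t/(C\sigma)}.
\end{align}

\subsection{Measures that convolution does not flatten}
For a probability measure $p$ on $\FF^k$, put $\HH_2(p)\coloneqq-\log_2\sum_xp(x)^2$. Note that $\HH_2(p*p)\geq\HH_2(p)$.

\begin{lemma}\label{l2.1}
Let $\theta\coloneqq\HH_2(p*p)-\HH_2(p)+1$. There is a subspace of dimension at most $\HH_2(p)+C\theta$ that has a coset of $p$-measure at least $2^{-C\theta}$.
\end{lemma}
\begin{proof}
By the weighted Balog--Szemer\'edi--Gowers theorem \cite[Section~1.4]{Tao}, if $K\geq2$ and $\|p*p\|_{\ell_2}\geq K^{-1}\|p\|_{\ell_2}$, then there are a set $A$ and a point $x$ with $\#(A+A)\leq K^C\#A$, $\#A\leq K^C\|p\|_{\ell_2}^{-2}$ and $p(x+A)\geq K^{-C}$. By the polynomial Freiman--Ruzsa theorem \cite[Theorem~1.2]{GGMT}, a set $A\subset\FF^k$ with $\#(A+A)\leq K'\#A$ is covered by at most $2K'^{12}$ cosets of a subspace with at most $\#A$ elements. Take $K=2^\theta$ and choose the heaviest coset.
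\end{proof}

\subsection{Flags}
Fix positive integers $m,n$ and put $V\coloneqq\FF^m$, with the usual bilinear form $a\cdot b$. Let $\chi(a,b)\coloneqq(-1)^{a\cdot b}$. For subspaces $X,Y\subset V$, the rank of the form on $X\times Y$ is
\[
 \rk(X,Y)\coloneqq\dim X-\dim(X\cap Y^\perp).
\]
It is symmetric, monotone, and subadditive with respect to sums of subspaces.

A \emph{flag} is a sequence $X=(X_l)_{0\leq l<n}$ of subspaces with $X_0\supset X_1\supset\cdots$. Repetitions are allowed, and $X_{-1}\coloneqq V$. Inclusions, intersections and sums of flags are taken levelwise. Define
\[
 \partial(X,Y)\coloneqq\min\{\codim T:\ T\subset V\text{ is a subspace},\ T\cap X_l\subset Y_l\text{ for all }l\}.
\]
This number does not increase when $X$ shrinks. By intersecting optimal subspaces, we get
\begin{align}\label{e2.4}
 \partial(X,Y\cap Z)\leq\partial(X,Y)+\partial(X,Z),\qquad
 \partial(X,Z)\leq\partial(X,Y)+\partial(X\cap Y,Z).
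\end{align}

\begin{lemma}\label{l2.2}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $T$ and $Z_0\supset Z_1\supset\cdots$ be subspaces of $V$. The sum of $\dim(Z_j/Z_{j+1})$ over those $j$ for which $T\cap Z_j\subset Z_{j+1}$ is at most $\codim T$.
\item $\partial(X,Y)=\sum_l\dim\bigl((X_l\cap Y_{l-1})/(X_l\cap Y_l)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dimension of the image of $Z_j$ in $V/T$ never increases, and for the indicated $j$ it drops by $\dim(Z_j/Z_{j+1})$. This proves (i). Applied to the chain $\cdots\supset X_l\cap Y_{l-1}\supset X_l\cap Y_l\supset\cdots$, it shows that the sum in (ii) is at most $\partial(X,Y)$. Conversely, choose $T_l$ with $T_l\cap X_l\cap Y_{l-1}=X_l\cap Y_l$ whose codimension is the $l$th term of the sum. By induction on $l$, the intersection $T$ of all $T_l$ satisfies $T\cap X_l\subset Y_l$.
\end{proof}

\subsection{Processes and their cost}
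The dyadic intervals of levels $0,\ldots,n-1$ are called \emph{nodes}. A \emph{path space} is a finite probability space $(\Omega,\PP)$ with a uniformly distributed dyadic interval $\II_n$ of level $n$, whose ancestors are denoted by $\II_0\supset\cdots\supset\II_{n-1}$, and a random variable $\omega$, the \emph{seed}. The seed is initially trivial. To \emph{enlarge} $\Omega$ is to multiply it by a finite probability space and to append the new coordinate to the seed. All objects are lifted to the product without a change of notation. For a node $I$ of level $l$, we write $\PP(\cdot\mid I)$ for conditioning on $\II_l=I$.

A \emph{process} is a sequence $\xi=(\xi_l)_{0\leq l<n}$ of random variables. Its \emph{atoms of level} $l$ are the events of positive probability obtained by fixing the value of
\[
 \mathcal G_l\coloneqq(\omega,\II_l,\xi_0,\ldots,\xi_l).
\]
A process $\zeta$ is \emph{determined by} $\xi$ if each $\zeta_l$ is a function of $\mathcal G_l$. With Shannon entropy $\HH$ and mutual information $\mathbb I$ measured in bits, the \emph{cost} of an arbitrary process $\zeta$ given $\xi$ is
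\[
 h(\zeta\mid\xi)\coloneqq\sum_l\HH(\zeta_l\mid\mathcal G_l,\zeta_{<l})
 =\HH(\zeta\mid\mathcal G_{n-1})+\sum_{l<n-1}\mathbb I(\zeta_{\leq l};\mathcal G_{l+1}\mid\mathcal G_l).
\]
The second form follows by telescoping $\HH(\zeta_{\leq l}\mid\mathcal G_l)$. We write $h(\zeta)$ if $\xi$ is trivial. By the first form, the cost is subadditive in $\zeta$, does not increase when information is added to $\xi$, is unaffected by enlargements, and satisfies $h(\xi,\zeta)\leq h(\xi)+h(\zeta\mid\xi)$. By the second form, a process determined by $(\xi,\zeta)$ has cost at most $h(\zeta\mid\xi)$ given $\xi$.

\section{The main results}\label{s3}
In this section, we state the convergence theorem and the two estimates on which it rests.

\subsection{Convergence}
\begin{theorem}\label{t3.1}
There is an absolute constant $\alpha\in(0,1)$ such that, for every $f\in L_1[0,1)$ and $\varrho>0$,
\begin{align}\label{e3.1}
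 \lambda\{s_*(f)>\varrho\}\lesssim\int_0^1\frac{|f|}{\varrho}\log^\alpha\Bigl(2+\frac{|f|}{\varrho}\Bigr)\,d\lambda.
\end{align}
Consequently, $s_N(f)\to f$ almost everywhere for every $f\in L(\log L)^\alpha$.
\end{theorem}

We deduce this from an estimate for bounded functions, proved in Section~\ref{s4}.

\begin{theorem}\label{t3.2}
There are absolute constants $\beta\in(0,1)$ and $C$ such that, if $m\geq1$ and $|f|\leq2^m$, then
\[
 \lambda\{s_*(f)>Cm^\beta\}\leq C\|f\|_1.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t3.1}]
Fix $\alpha\in(\beta,1)$. Let $f_0$ be the part of $f$ where $|f|\leq2$, and for $j\geq1$ let $f_j$ be the part where $2^{2^{j-1}}<|f|\leq2^{2^j}$. Theorem~\ref{t3.2}, applied to $2^{j\alpha}f_j$ with $m=2^{j+1}$, gives
\[
 \lambda\{s_*(f_j)>2C\,2^{-j(\alpha-\beta)}\}\lesssim2^{j\alpha}\|f_j\|_1\lesssim\int_0^1|f_j|\log^\alpha(2+|f|)\,d\lambda.
\]
Summing over $j$, we obtain \eqref{e3.1} for one absolute value of $\varrho$, and then for all $\varrho$ by homogeneity.

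Now let $f\in L(\log L)^\alpha$ and $f^T\coloneqq f\mathbf 1_{\{|f|>T\}}$. The series of the bounded function $f-f^T$ converges almost everywhere \cite{Billard}. Hence $\limsup_N|s_N(f)-f|\leq s_*(f^T)+|f^T|$ almost everywhere. By \eqref{e3.1}, the right-hand side tends to zero in measure as $T\to\infty$.
\end{proof}

\subsection{The maximal square function}
For $2^m$ arbitrary functions bounded by one, the largest of their quadratic variations has mean $O(m)$, by exponential integrability and the union bound. The next theorem saves a power of $m$ when the functions are tied together by a group structure. It is proved in Section~\ref{s6}.

\begin{theorem}\label{t3.3}
There is an absolute constant $c\in(0,1)$ with the following property. For $x\in[0,1)$, let $\mu_x$ be a probability measure on $\FF^m$ depending only on $I_n(x)$, and put $\varphi_a(x)\coloneqq\int\chi(a,b)\,d\mu_x(b)$. Then, uniformly in $n$,
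\[
 \int_0^1\max_{a\in\FF^m}\sum_{l<n}|d_{l+1}(\varphi_a)|^2\,d\lambda\lesssim m^{1-c}.
\]
\end{theorem}

\section{The estimate for bounded functions}\label{s4}
In this section, we deduce Theorem~\ref{t3.2}, with $\beta=1-c/7$, from Theorem~\ref{t3.3}. Since $s_N(f)=s_N(E_nf)$ for $N<2^n$, we may assume that $f=E_nf$ and consider only $N<2^n$. Put $\delta\coloneqq m^{-c/7}$. Let $O$ be the union of the dyadic intervals $I$ with $\langle|f|\rangle_I>1$, so that $\lambda(O)\leq\|f\|_1$. For $l<n$, define
\[
 S_l(N,x)\coloneqq|E_l(fw_N)(x)|+|d_{l+1}(fw_N)(x)|.
\]
This is the larger of the moduli of the means of $fw_N$ over the two halves of $I_l(x)$. It depends only on $I_l(x)$ and $\lfloor N/2^{l+1}\rfloor$. Moreover,
\begin{align}\label{e4.1}
 d_{j+1}(fw_N)=w_{N\oplus N'}\,d_{j+1}(fw_{N'})\qquad\text{if }N\oplus N'<2^{l+1}\text{ and }j>l.
\end{align}

\subsection{Frequencies with a large local coefficient}
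Let $\mathcal Q(x)$ be the maximum of $\sum_{j>l}|d_{j+1}(fw_N)(x)|^2$ over the pairs $(N,l)$ with $S_l(N,x)>\delta$, or zero if there is no such pair.

\begin{lemma}\label{l4.1}
$\lambda(\{\mathcal Q>\delta^2m\}\setminus O)\lesssim\|f\|_1$.
\end{lemma}
\begin{proof}
If $S_l(N,x)>\delta$, then by \eqref{e2.1} one of the integers $k=N$, $k=N\oplus2^l$ satisfies $|\langle fw_k\rangle_{I_l(x)}|>\delta/2$. Thus $I_l(x)$ lies in a maximal dyadic interval $I^*$ with $\langle|f|\rangle_{I^*}>\delta/2$. These intervals have total length at most $2\|f\|_1/\delta$. It is therefore enough to show that the set in question meets each $I^*\not\subset O$ in measure $\lesssim\delta|I^*|$.

Call a dyadic interval $I\subset I^*$ \emph{interior} if its level is less than $n$ and $I\not\subset O$. Call it \emph{terminal} if it is not interior but its parent is. The terminal intervals partition $I^*$, and $|f|$ has mean at most $2$ on each of them. Put $m'\coloneqq\lceil m/\delta^4\rceil$.

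We attach lists $(k_1,k_2,\ldots)$ of integers to these intervals. An interval inherits the list of its parent, and $I^*$ starts with the empty list. If $I$ is interior and has level $l$, then, as long as its list has fewer than $m'$ entries, we append an integer $k$ with $|\langle fw_k\rangle_I|>\delta/2$ that is not in the span of the list and of $[0,2^l)$, if there is one. We give this entry the sign of $\langle fw_k\rangle_I$. For $y\in I^*$, let $L(y)$ be the length of the list of the terminal interval containing $y$, and let $k_j$ and $\epsilon_j$ be its entries and their signs. Put $g(y)\coloneqq\sum_{j\leq L(y)}\epsilon_jw_{k_j}(y)$. Then
\[
 \langle fg\rangle_{I^*}\geq\tfrac\delta2\langle L\rangle_{I^*}.
\]
Given the interval at which $k_j$ is appended and the values $w_{k_1}(y),\ldots,w_{k_{j-1}}(y)$, the sign $w_{k_j}(y)$ has mean zero, by linear independence. So $g$ is a sum of $m'$ martingale differences bounded by one, and Azuma's inequality gives $\langle|g|^p\rangle_{I^*}^{1/p}\lesssim\sqrt{pm'}$. For $p=m+1$ we have $|f|^{p/(p-1)}\leq2|f|$. H\"older's inequality now yields $\delta\langle L\rangle_{I^*}\lesssim\sqrt{mm'}$, whence
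\begin{align}\label{e4.2}
 \lambda\{y\in I^*:\ L(y)=m'\}\lesssim\delta|I^*|.
\end{align}

Define $b(y)\in\FF^{m'+1}$ by $(-1)^{b_0}|f(y)|=f(y)$, by $(-1)^{b_j}=w_{k_j}(y)$ for $1\leq j\leq L(y)$, and by $b_j=0$ for $j>L(y)$. For $x$ in a terminal interval $T$, let $\mu_x$ be the image under $b$ of the measure $|f|\mathbf 1_T\,d\lambda/(2|T|)$, plus the multiple of the uniform measure that makes the mass equal to one.

Let $x\in I^*\setminus O$, $L(x)<m'$ and $S_l(N,x)>\delta$. The list of $I_l(x)$ is not full, so some linear combination $N'=\bigoplus_ja_jk_j$ of its entries satisfies $N\oplus N'<2^{l+1}$. Take $a_0=1$ and let the remaining coordinates of $a$ be zero. Then $\varphi_a=\frac12\langle fw_{N'}\rangle_T$ on every terminal interval $T\subset I_l(x)$. Since $x\notin O$, each $I_j(x)$ with $l\leq j\leq n$ is a union of terminal intervals. By \eqref{e4.1}, it follows that
\[
 \mathcal Q(x)\leq4\max_a\sum_j|d_{j+1}(\varphi_a)(x)|^2,
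\]
where the differences are taken inside $I^*$. By Theorem~\ref{t3.3}, rescaled to $I^*$, the right-hand side has mean $\lesssim m^{1-c}\delta^{-4}=\delta^3m$. Markov's inequality and \eqref{e4.2} complete the proof.
\end{proof}

\subsection{The union bound}
\begin{lemma}\label{l4.2}
For $\sigma>0$, there is a family $\mathcal P_\sigma$ of pairs $(I,N')$ with
\[
 \sum_{(I,N')\in\mathcal P_\sigma}|I|\leq2^{m+1}\sigma^{-2}\|f\|_1
\]
and the following properties. If $(I,N')\in\mathcal P_\sigma$ and $I$ has level $l'$, then $S_{l'}(N',\cdot)>\sigma$ on $I$. If $S_l(N,x)>\sigma$, then some $(I,N')\in\mathcal P_\sigma$ satisfies $I\supset I_l(x)$ and $N\oplus N'<2^{l+1}$.
\end{lemma}
\begin{proof}
Consider the rectangles $I\times[N',N'+2^{l+1})$, where $I$ has level $l<n$, $N'<2^n$ is a multiple of $2^{l+1}$, and $S_l(N',\cdot)>\sigma$ on $I$. Order them by inclusion of the first factors and reverse inclusion of the second. Let $\mathcal P_\sigma$ correspond to the maximal ones, which are disjoint. For each of these choose a half $I^+$ of $I$ with $|\langle fw_{N'}\rangle_{I^+}|>\sigma$. The functions $\mathbf 1_{I^+}w_{N'}$ are orthogonal, so $\sum|I^+|\sigma^2\leq\|f\|_2^2\leq2^m\|f\|_1$.
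\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3.2}]
Put $\sigma_k\coloneqq2^{-k}\delta$. Fix $(I,N')\in\mathcal P_{\sigma_k}$, with $I$ of level $l'$, and put $M_j\coloneqq E_j(fw_{N'})$ on $I$. We bound the sums
\begin{align}\label{e4.3}
 \sum_{j_1<j<j_2}N'_j(M_{j+1}-M_j)(x)\qquad(j_1\geq l')
\end{align}
outside an exceptional set.

Let $k=0$. By \eqref{e2.2}, at the points of $I$ with $\mathcal Q\leq\delta^2m$, all sums \eqref{e4.3} are $O(\delta m)$ outside a set of measure $\lesssim8^{-m}|I|$.

Let $k\geq1$ and $\sigma=\sigma_k$. Here we consider only the sums in which $S_j\coloneqq S_j(N',x)\leq2\sigma$ throughout. Let $\rho_1$ be the first $j\geq l'$ with $S_j\leq2\sigma$, let $\rho'_i$ be the first $j>\rho_i$ with $S_j>8\sigma$, and let $\rho_{i+1}$ be the first $j>\rho'_i$ with $S_j\leq2\sigma$; the value is $n$ if there is no such $j$. These are stopping times. If $\rho'_i<n$, then
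\[
 |M_{\rho'_i}-M_{\rho_i}|+|M_{\rho'_i+1}-M_{\rho'_i}|>6\sigma.
\]
By orthogonality, the mean number of indices $i$ with $\rho_i<n$ is $\lesssim4^m\sigma^{-2}$. For these $i$, we have $|M_j|\leq8\sigma$ for $\rho_i\leq j\leq\rho'_i$, and each sum under consideration lies within one of these ranges. Apply \eqref{e2.3} conditionally at each time $\rho_i$. It follows that the sums are $O(\sigma(m+k))$ outside a set of measure $\lesssim2^{-m}\sigma^3|I|$.

By Lemmas~\ref{l4.1} and~\ref{l4.2}, all these exceptional sets, together with $O$ and $\{\mathcal Q>\delta^2m\}$, have measure $\lesssim\|f\|_1$. Take $x$ outside them and $N<2^n$. Let $l_k$ be the first $l$ with $S_l(N,x)>\sigma_k$, or $n$ if there is none, and put $l_{-1}\coloneqq n$. The terms of the sum in \eqref{e2.1} with $l<\min_kl_k$ vanish. Consider a nonempty range $l_k\leq l<l_{k-1}$. Its first term has modulus at most $2\sigma_k$ if $k\geq1$, and at most $1$ if $k=0$. By Lemma~\ref{l4.2} and \eqref{e4.1}, the other terms add up, apart from a sign, to one of the sums estimated above. Hence
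\[
 |s_N(f)(x)|\lesssim1+\sum_{k\geq0}\sigma_k(m+k)\lesssim\delta m=m^{1-c/7}.\qedhere
\]
\end{proof}

\section{Matchings}\label{s5}
In the proof of Theorem~\ref{t3.3}, the maximizing frequency $a$ and the point $b$ live on two separate path spaces $(\Omega,\PP)$ and $(\Omega',\PP')$. At each node they are paired independently. In this section, we describe how to split these pairs into product sets that persist over many levels. Primes refer to $\Omega'$.

\begin{definition}\label{d5.1}
A \emph{matching} consists of processes $\xi$ on $\Omega$ and $\xi'$ on $\Omega'$, called the \emph{records}, and of finitely many \emph{episodes}. An episode $e$ has a number $\pi_e>0$ and a set $\mathcal T_e$ of nodes. This set has a largest element $I_e$, its \emph{root}, and with each node it contains all nodes between that node and the root. For $I\in\mathcal T_e$ of level $l$, there are events $S_{e,I}\subset\Omega$ and $S'_{e,I}\subset\Omega'$, on which $\II_l=I$. The following conditions hold on both sides.
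\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $S_{e,I}$ is a union of atoms of $\xi$ of level $l$, and for fixed $I$ these events are disjoint.
\item $S_{e,I_1}\subset S_{e,I_2}$ if $I_1\subset I_2$.
\item $\pi_e/2\leq\PP(S_{e,I}\mid I)\leq2\pi_e$.
\end{enumerate}
The \emph{complexity} is the largest of $\sum_e\pi_e|I_e|$, $h(\xi)$ and $h(\xi')$. The \emph{cell} $(e,I)$ is the set of triples $(I,x,y)$ with $x\in S_{e,I}$ and $y\in S'_{e,I}$. The \emph{pair measure} $\gamma$ gives such a triple the mass
\[
 \gamma(I,x,y)\coloneqq\pi_e^{-1}|I|\,\PP(x\mid I)\,\PP'(y\mid I).
\]
A process on $\Omega$ is \emph{public} if it is determined by $\xi$ and its $l$th term is constant on each $S_{e,I}$ of level $l$; likewise on $\Omega'$.
\end{definition}

The \emph{trivial matching} has trivial records and one episode, with $\pi_e=1$, all nodes, and the full events $\{\II_l=I\}$. Its pair measure is denoted by $\gamma_0$. From now on flags are random. At a triple $(I,x,y)$ of level $l$, an expression such as $\rk(X,X')$ means $\rk(X_l(x),X'_l(y))$. By (b), a point $x$ stays in an episode for an interval of levels that begins at the root. We call this interval a \emph{visit}. By (c), if the complexity is at most $N$, then the expected number of visits is at most $2N$.

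\begin{lemma}\label{l5.2}
Suppose that a matching has complexity at most $N$, and let $\zeta,\zeta'$ be processes on $\Omega,\Omega'$. On enlarged spaces, there is a matching with records $(\xi,\zeta)$, $(\xi',\zeta')$ and complexity
\[
 \lesssim N+h(\zeta\mid\xi)+h(\zeta'\mid\xi'),
\]
whose pair measure projects to $\gamma/4$. Each new cell lies over an old cell. Each of its two sides is the product of an atom of the new record in the old space and an event depending on the new coordinate of the seed.
\end{lemma}

We call this the \emph{refinement by} $\zeta,\zeta'$. It makes $\zeta,\zeta'$ public, and public processes remain public.

\begin{proof}
Let $\alpha_l$ be the atom of $(\xi,\zeta)$ of level $l$ containing $x$, and put $p(\alpha_l)\coloneqq\PP(\alpha_l\mid\II_l)$. Then
\[
 p(\alpha_l)=p(\alpha_{l-1})\rho_l\sigma_l,\qquad
 \rho_l\coloneqq2\PP(\II_l\mid\alpha_{l-1}),\quad
 \sigma_l\coloneqq\PP(\alpha_l\mid\alpha_{l-1},\II_l)\leq1.
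\]
Also $p(\alpha_0)=\PP(\omega)\sigma_0$ with $\sigma_0\coloneqq\PP(\alpha_0\mid\omega)$, and $p(\alpha_{n-1})\leq\PP(\omega)$ because the seed is independent of the path. Therefore
\begin{align}\label{e5.1}
 \EE\sum_l\log_2\rho_l\leq\EE\sum_l\log_2(1/\sigma_l)=h(\xi,\zeta)\eqqcolon h.
\end{align}

Divide the levels into \emph{runs}. A run that begins at $l_0$ continues through $l$ as long as $x$ neither enters nor leaves an episode and
\[
 \prod_{l_0<j\leq l}\sigma_j>\tfrac34,\qquad \tfrac34\leq\prod_{l_0<j\leq l}\rho_j\leq\tfrac43.
\]
At the first level where one of these requirements fails, a new run begins. By \eqref{e5.1}, the first inequality fails $O(h)$ times on average. For the $k$th run, let $\Pi_k$ be the product of the $\rho_j$ after its beginning, up to and including the beginning of the next run, or up to level $n-1$. Since $\EE(1/\rho_j\mid\alpha_{j-1})\leq1$, the conditional mean of $1/\Pi_k$ at the beginning of the run is at most one. By \eqref{e5.1},
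\[
 \EE\sum_k\bigl(\ln\Pi_k+1/\Pi_k-1\bigr)\leq h.
\]
The summands are nonnegative, and they are $\gtrsim1$ when $\Pi_k\notin[3/4,4/3]$. Hence the expected number of runs inside episodes is $\lesssim N+h$.

Now identify a run $r$ inside an episode with its first atom $\alpha_r$, and put $p_r\coloneqq p(\alpha_r)$. The condition on the $\sigma_j$ ensures that at each node at most one atom continues $r$. The nodes where there is one form a subtree $\mathcal T_r$, and such an atom $\alpha$ has $p_r/2\leq p(\alpha)\leq2p_r$. We have shown that $\sum_r\PP(\alpha_r)\lesssim N+h$. Do the same on $\Omega'$. By (c), the runs $r'$ of an episode $e$ satisfy, for each $I\in\mathcal T_e$,
\begin{align}\label{e5.2}
 \sum_{r':\,I\in\mathcal T_{r'}}\frac{p_{r'}}{4\pi_e}\leq1.
\end{align}

The new episodes are the pairs $(r,r')$ of runs of the same episode $e$ for which $\mathcal T_r\cap\mathcal T_{r'}$ is nonempty. This intersection is the new subtree, and its root is the smaller of the two roots. Put $\pi_{(r,r')}\coloneqq p_rp_{r'}/(4\pi_e)$. For fixed $r$, assign to each $r'$ a set $F_{r,r'}\subset[0,1]$ of measure $p_{r'}/(4\pi_e)$, so that the sets of new episodes with a common node are disjoint. By \eqref{e5.2}, this can be done greedily, going down $\mathcal T_r$. Enlarge $\Omega$ by the finite algebra generated by these sets. The first side of a cell of $(r,r')$ is the product of the atom continuing $r$ and $F_{r,r'}$. The second side is defined symmetrically.

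Conditions (a)--(c) are clear. Every pair of atoms in an old cell belongs to exactly one pair of runs, and
\[
 \frac1{\pi_{(r,r')}}\cdot\frac{p_{r'}}{4\pi_e}\cdot\frac{p_r}{4\pi_e}=\frac1{4\pi_e}.
\]
So the new pair measure projects to $\gamma/4$. Finally, charge each new episode to one of its two runs with the same root. By \eqref{e5.2} and its counterpart, the sum in the definition of the complexity is at most $\sum_r\PP(\alpha_r)+\sum_{r'}\PP'(\alpha_{r'})$.
\end{proof}

The next proposition is proved in Section~\ref{s7}. It concerns two random flags that are nearly orthogonal for a fair proportion of the triples. After few dimensions have been removed from each flag, counted once over all levels, their orthogonality is explained by public flags of a simple matching.

\begin{proposition}\label{p5.3}
There are absolute constants $C_0\geq1$ and $R_0$ with the following property. Let $R\geq R_0$, let $U,U'$ be flags in $\FF^m$ on $\Omega,\Omega'$, and let $0\leq q(I,x,y)\leq t(I)$. Suppose that $\rk(U,U')\leq mR^{-C_0}$ wherever $q>0$, and that
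\[
 Z\coloneqq\int q\,d\gamma_0\geq R^{-1/C_0}\int t\,d\gamma_0>0.
\]
Then, on enlarged spaces, there are a matching of complexity at most $R^{C_0}$, with records determined by $U$ and $U'$, and public flags $J,J'$ such that
\[
 \EE\,\partial(U,J)+\EE'\partial(U',J')\lesssim\frac mR,\qquad
 \int_{\{J\perp J'\}}q\,d\gamma\geq R^{-1/2}Z.
\]
\end{proposition}

\section{The square function estimate}\label{s6}
In this section, we derive Theorem~\ref{t3.3} from Proposition~\ref{p5.3}.

\subsection{Spread measures}
Let $0<\eta\leq1/2$. A probability measure on an affine space over $\FF$ is \emph{$\eta$-spread} if every affine subspace of codimension $k$ has measure at most $2^{1-\eta k}$.

\begin{lemma}\label{l6.1}
There is an absolute constant $C_1\geq1$ with the following property. Let $\mu,\mu'$ be $\eta$-spread on cosets of subspaces $U,U'\subset V$ with $\rk(U,U')\geq\eta^{-C_1}$. Then the operator from $L_2(\mu')$ to $L_2(\mu)$ with kernel $\chi$ has norm at most $\eta$.
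\end{lemma}
\begin{proof}
Translations multiply the kernel by signs depending on one variable, so we may assume that the cosets are $U$ and $U'$. We may also pass to the quotients by $U\cap U'^\perp$ and $U'\cap U^\perp$, which preserves spreadness. Thus both spaces have dimension $r\coloneqq\rk(U,U')$, and the form is nondegenerate.

Let $C\geq1$ be the constant of Lemma~\ref{l2.1}. Put $\eta_j\coloneqq\min\{\eta(1+\frac1{9C})^j,\frac23\}$ and $b_j\coloneqq2^{j+1}-1$. We claim that the image $p$ of $\mu^{*2^j}$ in any quotient of dimension $k$ satisfies
\[
 \HH_2(p)\geq\eta_jk-b_j.
\]
For $j=0$ this follows from spreadness. Assume it for $j$. If $\HH_2(p)\geq2k/3$, then the same holds for $p*p$. Otherwise, take $\theta$ and a subspace $T$ from Lemma~\ref{l2.1}. The image of $p$ modulo $T$ has an atom of mass at least $2^{-C\theta}$, so the hypothesis for this quotient gives
\[
 2C\theta\geq\eta_j(k-\dim T)-b_j\geq\eta_jk/3-C\theta-b_j.
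\]
Hence $\HH_2(p*p)=\HH_2(p)+\theta-1\geq\eta_{j+1}k-2b_j-1$, which proves the claim.

Consequently, there is an even $L\leq\eta^{-C'}$, with $C'$ absolute, such that $\HH_2(\mu^{*L})$ and $\HH_2(\mu'^{*L})$ are at least $2r/3-2L$. Let $\Phi(i,j)$ be the mean of $\chi$ with respect to $\mu^{*i}\otimes\mu'^{*j}$. By Parseval's identity,
\[
 \Phi(L,L)\leq2^{r/2}\|\mu^{*L}\|_{\ell_2}\|\mu'^{*L}\|_{\ell_2}\leq2^{2L-r/6}.
\]
The number $\Phi(2,2)$ is the sum of the fourth powers of the singular values of our operator. Two applications of Jensen's inequality give $\Phi(L,L)\geq\Phi(2,2)^{L^2/4}$. So the norm is at most $2^{(2L-r/6)/L^2}$, which is at most $\eta$ if $C_1$ is large.
\end{proof}

\subsection{Reduction to nearly orthogonal flags}
\begin{proof}[Proof of Theorem~\ref{t3.3}]
The integral is at most $2^m$, so we may assume that $m$ is large. Put
\[
 R\coloneqq m^{1/(C_0+C_1)},\qquad\eta\coloneqq1/R,\qquad\Lambda\coloneqq R^{1/(3C_0)}.
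\]
Let $\Omega$ consist of the dyadic intervals of level $n$, and let the random vector $\mathbf a$ attain the maximum in the theorem. Let $\Omega'$ carry a uniform interval of level $n$ and a vector $\mathbf b$ with conditional law $\mu_x$, where $x$ is in this interval. On $\{\II_l=I\}\subset\Omega'$, let $\epsilon_I=\pm1$ indicate which half of $I$ is $\II_{l+1}$. We have to estimate
\[
 \mathcal S\coloneqq\EE\sum_l\Delta(\II_l,\mathbf a)^2,\qquad
 \Delta(I,a)\coloneqq\EE'\bigl(\epsilon_I\chi(a,\mathbf b)\mid I\bigr).
\]

\emph{Step 1: making the conditional laws spread.} We maintain an affine subspace containing $\mathbf a$, initially $V$. At level $l$, consider the law of $\mathbf a$ given $\II_l$ and all previous answers. If it is not $\eta$-spread on the current affine subspace, then choose an affine subspace of relative codimension $k$ and probability $p>2^{1-\eta k}$, and ask whether it contains $\mathbf a$. If it does, it becomes the current subspace. Repeat until the law is spread. This terminates, since each answer reduces the support or the dimension.

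Let $\zeta_l$ be the string of answers at level $l$, and let $U_l$ be the direction of the resulting affine subspace. An answer has entropy at most $p\log_2(e/p)\leq2\eta pk$, and $pk$ is the expected drop in dimension. Hence $h(\zeta)\leq2\eta m$. Define $\zeta'$ and $U'$ from $\mathbf b$ in the same way.

\emph{Step 2: discarding pairs of large rank.} Put $g_I(\mathbf b)\coloneqq\EE'(\epsilon_I\mid I,\mathbf b)$ and $\iota(I)\coloneqq\EE'(g_I^2\mid I)$. By Pinsker's inequality and the chain rule,
\[
 \sum_I|I|\,\iota(I)\leq2\,\mathbb I(\mathbf b;\II_n)\leq2m.
\]
An atom $\alpha'$ of $\zeta'$ at the node $I$ is specified by $I$ and a condition on $\mathbf b$. Therefore
\[
 \Delta(\alpha',a)\coloneqq\EE'\bigl(\epsilon_I\chi(a,\mathbf b)\mid\alpha'\bigr)=\EE'\bigl(g_I(\mathbf b)\chi(a,\mathbf b)\mid\alpha'\bigr),
\]
and $\Delta(I,a)$ is the average of these numbers. Put $\iota(\alpha')\coloneqq\EE'(g_I^2\mid\alpha')$, so that $\Delta(\alpha',a)^2\leq\iota(\alpha')$. Call $\alpha'$ \emph{light} if $\iota(\alpha')\leq t(I)\coloneqq\Lambda\iota(I)$. The other atoms have conditional probability at most $1/\Lambda$. By the Cauchy--Schwarz inequality,
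\[
 \Delta(I,a)^2\leq\frac{2\iota(I)}\Lambda+2\sum_{\alpha'\text{ light}}\PP'(\alpha'\mid I)\,\Delta(\alpha',a)^2.
\]
For a triple $(I,x,y)$, let $\alpha\ni x$ and $\alpha'\ni y$ be the atoms of $\zeta$ and $\zeta'$ at $I$. Define $q\coloneqq\EE(\Delta(\alpha',\mathbf a)^2\mid\alpha)$ if $\alpha'$ is light and $\rk(U,U')\leq R^{C_1}=mR^{-C_0}$, and $q\coloneqq0$ otherwise. Then $q\leq t$. If the rank is larger, then this conditional expectation is at most $\eta^2\iota(\alpha')$, by Lemma~\ref{l6.1}. With $Z=\int q\,d\gamma_0$, we obtain
\begin{align}\label{e6.1}
 \mathcal S\lesssim m/\Lambda+\eta^2m+Z.
\end{align}
If $Z\leq m/\Lambda$, we are done. Otherwise $Z\geq R^{-1/C_0}\int t\,d\gamma_0$, because $\int t\,d\gamma_0\leq2\Lambda m$. Take the matching and the flags $J,J'$ from Proposition~\ref{p5.3}.

\emph{Step 3: each episode contributes a bounded amount.} Let $\kappa_l$ be the coset of $U_l\cap J_l$ containing $\mathbf a$. Given $\kappa_{l-1}$ and $\zeta_{\leq l}$, the vector $\mathbf a$ is known modulo $U_l\cap J_{l-1}$. By Lemma~\ref{l2.2}\,(ii), $h(\kappa\mid\xi,\zeta)\leq\EE\,\partial(U,J)$. Define $\kappa'$ similarly, and refine by $(\zeta,\kappa)$ and $(\zeta',\kappa')$. The new matching has complexity $\lesssim R^{C_0}+\eta m+m/R\lesssim m/R$. Let $\widetilde\gamma$ be its pair measure.

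The sides of the old cells are unions of atoms of $\zeta$ and $\zeta'$, and the seeds are independent of the original variables. Thus Jensen's inequality gives
\begin{align}\label{e6.2}
 R^{-1/2}Z\leq\int_{\{J\perp J'\}}q\,d\gamma
 \leq4\int_{\{J\perp J'\}}\bigl|\EE'\bigl(\epsilon_I\chi(\mathbf a(x),\mathbf b)\mid S'_{e,I}\bigr)\bigr|^2\,d\widetilde\gamma,
\end{align}
where $(e,I)$ is the new cell of the triple.

Fix a new episode $e$ and a maximal node $I^*\in\mathcal T_e$ at which $J\perp J'$. On the two sides of the cell $(e,I^*)$, the vectors $\mathbf a$ and $\mathbf b$ lie in cosets $a_0+Y$ and $b_0+Y'$ with $Y\perp Y'$. Hence
\[
 \chi(\mathbf a,\mathbf b)=\chi(a_0,\mathbf b)\,\chi(\mathbf a-a_0,b_0)
\]
on this cell and, by (b), on all cells of $e$ below it. For $I\subset I^*$, let $S'_I\coloneqq S'_{e,I}$ if $I\in\mathcal T_e$, and $S'_I\coloneqq\varnothing$ otherwise. Put
\[
 z_I\coloneqq\EE'\bigl(\chi(a_0,\mathbf b)\mathbf 1_{S'_I}\mid I\bigr),\qquad
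 v_I\coloneqq\EE'\bigl(\epsilon_I\chi(a_0,\mathbf b)\mathbf 1_{S'_I}\mid I\bigr).
\]
By (c), the cell $(e,I)$ contributes at most $4|I|v_I^2/\pi_e$ to the last integral in \eqref{e6.2}. If $I^\pm$ are the halves of $I$, then $z_I\pm v_I$ and $z_{I^\pm}$ have modulus at most $4\pi_e$ and differ by at most $\PP'(S'_I\setminus S'_{I^\pm}\mid I^\pm)$. Therefore
\[
 |I|v_I^2\leq\sum_\pm|I^\pm|z_{I^\pm}^2-|I|z_I^2+8\pi_e\Bigl(\PP'(S'_I)-\sum_\pm\PP'(S'_{I^\pm})\Bigr).
\]
Summing over $I$, we get $\sum_I|I|v_I^2\leq8\pi_e\PP'(S'_{I^*})\leq16\pi_e^2|I^*|$. The nodes $I^*$ are disjoint, so $e$ contributes at most $64\pi_e|I_e|$. Thus the right-hand side of \eqref{e6.2} is $\lesssim m/R$, and $Z\lesssim mR^{-1/2}$. By \eqref{e6.1}, the theorem follows.
\end{proof}

\section{Separation of nearly orthogonal flags}\label{s7}
In this section, we prove Proposition~\ref{p5.3}. We start from $J=J'=\{0\}$ and repeatedly reduce $\partial(U,J)$ and $\partial(U',J')$ by a constant factor. To do so we approximate $U$ and $U'$ by flags of low cost. If these are nearly orthogonal for almost all pairs, then Lemma~\ref{l7.3}\,(ii) provides the reduction. If they are not, we discard the bad pairs and the density of $q$ increases. On average a step may multiply the complexity only by a constant, so it can use only a coarse approximation. We therefore maintain approximations of all precisions at once, each built from a finer one.

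\subsection{Regularization}
Consider three flags $X\subset A$ and $J$ on $\Omega$, and three flags $X'\subset A'$ and $J'$ on $\Omega'$. We call them a \emph{system with parameters} $(K,M,N)$, where $K\geq2$ and $M,N>0$, if $J,J'$ are public and
\[
 \EE\,\partial(A,J)\leq M,\qquad\EE'\partial(A',J')\leq M.
\]
We always put $u\coloneqq M/N$. The system is \emph{regular} if $A,A'$ are public too and the following holds on both sides of every cell: for each subspace $T$ with $A\cap J\subset T\subset A$ and $k\coloneqq\dim(A/T)\geq K^2u$,
\begin{align}\label{e7.1}
 \PP\bigl(\dim((X+T)/T)\leq k/K\bigm|S_{e,I}\bigr)<1/K.
\end{align}

\begin{lemma}\label{l7.1}
Let finitely many systems be given in a matching of complexity at most $N_0$. For each of them there are flags $\widetilde A\subset A$ and $\widetilde A'\subset A'$ with
\[
 \EE\,\partial(X,\widetilde A)\leq M/K,\qquad\EE'\partial(X',\widetilde A')\leq M/K,
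\]
such that, after one refinement, all the systems $(X\cap\widetilde A,\widetilde A,J)$, $(X'\cap\widetilde A',\widetilde A',J')$ are regular. The new complexity is
\[
 \lesssim N_0+\sum\bigl(N/K+h(A\mid\xi)+h(A'\mid\xi')\bigr),
\]
where the sum is over the systems.
\end{lemma}
\begin{proof}
We treat $\Omega$. At level $l$, start with $\widetilde A=\widetilde A_{l-1}\cap A_l$ for each system. Condition on the seed, $\II_l$, the record and all flags $A$ up to level $l$, and all previous answers. Suppose that, for some system and some $T$, inequality \eqref{e7.1} fails for this conditional law and the current $(X\cap\widetilde A,\widetilde A,J)$. Then ask whether the event in \eqref{e7.1} occurs, and if it does, replace $\widetilde A$ by $T$. Repeat as long as possible. Each answer reduces the conditioning event or a dimension, so this terminates and defines $\widetilde A_l$.

Fix a system, and let $T_0$ be optimal in the definition of $\partial(A,J)$. Each replacement retains $\widetilde A\cap J_l\supset\widetilde A\cap T_0$. By Lemma~\ref{l2.2}\,(i), the numbers $k$ of all replacements add up to at most $\partial(A,J)$. A replacement removes at most $k/K$ dimensions from $X_l\cap\widetilde A$, so $\partial(X,\widetilde A)\leq\partial(A,J)/K$ by Lemma~\ref{l2.2}\,(ii). Each question leads, with conditional probability at least $1/K$, to a replacement with $k\geq K^2u$. So the expected number of questions for this system is at most $M/(Ku)=N/K$, and each answer has entropy at most one.

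Refine by the flags $A$ and the answers, and likewise on $\Omega'$. By Lemma~\ref{l5.2}, the conditional laws on the sides of the new cells are those for which the procedure stopped.
\end{proof}

\subsection{Sampling}
In this subsection, we fix a regular system with parameters $(K,M,N)$ in a matching of complexity at most $N$. We also fix a set of cells, called \emph{active}, and let $\ww$ be the restriction of $t\,d\gamma$ to them. We assume that $|\ww|>0$. Put
\begin{align}\label{e7.2}
 \Gamma_0\coloneqq\bigl\{J\perp J',\quad\rk(A,A')\leq e^Ku,\quad\rk(X,X')\leq K^{-10}u\bigr\}.
\end{align}

\begin{lemma}\label{l7.2}
Let $Y'$ be a flag with $X'\subset Y'\subset A'$. Suppose that $\rk(X,Y')\leq v$ on a set $\Gamma\subset\Gamma_0$ of triples, and let $L\geq NK^4$. After enlarging $\Omega$, there is a flag $W\subset A$ with $h(W\mid\xi)\leq2L$, $\EE\,\partial(X,W)\leq2Lv$, and
\begin{align}\label{e7.3}
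 \ww\bigl(\Gamma\cap\{\rk(W,Y')>K^3M/L\}\bigr)\lesssim|\ww|/K.
\end{align}
If $\ww(\Gamma^c)\leq\kappa|\ww|$ with $0<\kappa\leq1/2$, then $h(W\mid\xi)\lesssim L\kappa\log(1/\kappa)$.
\end{lemma}
\begin{proof}
Take a large integer $P$. For each active cell $(e,I)$, append $P$ independent trials to the seed of $\Omega$. With probability $Lt(I)/(P|\ww|)$, a trial produces a \emph{sample} $y$ with law $\PP'(\cdot\mid S'_{e,I})$; otherwise it produces nothing. At level $l$, a point $x$ starts with $W=W_{l-1}\cap A_l$ and goes through the trials of its cell, if it is in an active one. A sample $y$ is \emph{accepted} if $(I,x,y)\in\Gamma$, and then $W$ is replaced by $W\cap Y'_l(y)^\perp$. The result is $W_l$.

By (c), the $\ww$-mass of an active cell is within a factor $2$ of $t(I)\PP(S_{e,I})$. Hence the expected number of samples seen by $x$ is at most $2L$, and the expected number of rejected ones is at most $2L\ww(\Gamma^c)/|\ww|$. The flag $W$ is determined by the record and one bit per sample. This gives $h(W\mid\xi)\leq2L$. For the last assertion, bound the entropy of these bits by their cross entropy with respect to independent bits that reject with probability $\kappa$. An accepted sample removes at most $v$ dimensions from $X_l\cap W$, so $\EE\,\partial(X,W)\leq2Lv$ by Lemma~\ref{l2.2}\,(ii).

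Call an accepted sample \emph{large} if it removes more than $K^3M/L$ dimensions from $W$. Before each trial of level $l$, the current space contains $W_l$ and is independent of that trial. Thus the expected number of large samples is at least $L/(2|\ww|)$ times the left-hand side of \eqref{e7.3}. It remains to show that this number is $\lesssim L/K$.

Before a trial, put $k\coloneqq\rk(W\cap J_l,A'_l)$, where $A'_l$ is the value on the other side of the cell. During a visit, $k$ does not increase. Let $p$ be the probability that a sample of this trial would be accepted. We distinguish three kinds of trials.

\emph{Trials with $p<2/K$.} They produce at most $4L/K$ accepted samples on average.

\emph{Trials with $p\geq2/K$ and $k\geq K^2u$.} The cell meets $\Gamma_0$, so $J\perp J'$ on it and $k\leq e^Ku$. The subspace $T\coloneqq A'_l\cap(W\cap J_l)^\perp$ contains $A'_l\cap J'_l$ and has codimension $k$ in $A'_l$. By \eqref{e7.1} on $\Omega'$, with probability at least $1/K$ a sample is accepted and satisfies $\rk(W\cap J_l,X'_l(y))>k/K$. Since $X'\subset Y'\subset A'$, such a sample multiplies $k$ by at most $1-1/K$. This can happen at most $K^2+1$ times in a visit. So these trials produce at most $2NK(K^2+1)\lesssim L/K$ samples on average.

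\emph{Trials with $k<K^2u$.} At the first such trial of a visit, choose a subspace of codimension $k$ whose intersection with $W\cap J_l$ is orthogonal to $A'_l$. It keeps this property for the rest of the visit. Let $T$ be the intersection of these subspaces over all visits with an optimal subspace for $\partial(A,J)$. At every trial of this kind, $T\cap W$ lies in $J_l$, and hence it is orthogonal to $A'_l$ and survives the replacement. By Lemma~\ref{l2.2}\,(i), these trials remove at most $\codim T$ dimensions from $W$ in total. Since $\EE\codim T\leq M+2NK^2u\leq3K^2M$, they produce at most $3L/K$ large samples on average.
\end{proof}

\begin{lemma}\label{l7.3}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item On enlarged spaces there are flags $W,W'$, of cost $\lesssim NK^9$ given the records, such that
\begin{align}\label{e7.4}
 \EE\,\partial(X,W)+\EE'\partial(X',W')\lesssim M/K
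\end{align}
and $\ww(\Gamma_0\cap\{\rk(W,W')>K^{-2}u\})\lesssim|\ww|/K$.
\item Suppose that $\ww(\Gamma_0^c)\leq K^{-5}|\ww|$. After a refinement of complexity $\lesssim N\log K$, there are a public flag $W$ and a flag $W'$, determined by $X'$ and the record, such that \eqref{e7.4} holds and $\ww\{W\not\perp W'\}\lesssim|\ww|/K$.
\end{enumerate}
\end{lemma}
Here and below, the active cells of a refinement are those lying over active cells.
\begin{proof}
(i) Apply Lemma~\ref{l7.2} with $Y'=X'$, $\Gamma=\Gamma_0$, $v=K^{-10}u$ and $L=NK^9$. This gives $W$ with $\EE\,\partial(X,W)\leq2M/K$. The set $\Gamma_1\coloneqq\Gamma_0\cap\{\rk(W,X')\leq K^{-6}u\}$ satisfies $\ww(\Gamma_0\setminus\Gamma_1)\lesssim|\ww|/K$. Now apply the lemma with the two spaces interchanged, with $Y=W+X$, $\Gamma=\Gamma_1$, $v=2K^{-6}u$ and $L=NK^5$. This gives $W'$ with $\EE'\partial(X',W')\leq4M/K$, and \eqref{e7.3} is the required bound on $\Gamma_1$.

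(ii) Apply Lemma~\ref{l7.2} with $Y'=X'$, $\Gamma=\Gamma_0$, $v=K^{-10}u$, $L=NK^5$ and $\kappa=K^{-5}$. The flag $W$ has cost $\lesssim N\log K$. Refine by it. Let $W'_l(y)$ be the intersection of the spaces $W_j^\perp$ over the levels $j\leq l$ at which $y$ lies in a cell and $\rk(W_j,X'_j(y))\leq K^{-2}u$. Here $W_j$ is the value on the other side of that cell. Since $W_j^\perp$ increases during a visit, $W'$ changes at most once per visit. By Lemma~\ref{l2.2}\,(ii),
\[
 \EE'\partial(X',W')\lesssim K^{-2}u\cdot N\log K\lesssim M/K.
\]
Finally, $W\perp W'$ on every triple with $\rk(W,X')\leq K^{-2}u$. The other triples have weight $\lesssim|\ww|/K$, by \eqref{e7.3} and the hypothesis.
\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Proposition~\ref{p5.3}]
Let $Q$ be a sufficiently large absolute constant. Until the last step, implied constants do not depend on $Q$. For $i\geq0$ put
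\[
 \ell_i\coloneqq10^{i+2},\qquad k_i\coloneqq Q^{\ell_i},\qquad K_i\coloneqq k_i^{10},\qquad H\coloneqq Q^{3000},\qquad B\coloneqq K_0^6.
\]
Note that $K_{i+1}=K_i^{10}$. Take $C_0\coloneqq\max\{10^9,8B\}$ and $R_0\coloneqq Q^{100}$. Let $\nu\coloneqq\lfloor\log_QR\rfloor$ and $G\coloneqq2\cdot10^5\nu$. Let $r\geq1$ be least with $\ell_r\geq\nu$, so that $\ell_r\leq10\nu$. For an integer $d>\ell_0$, let $i(d)$ be the least $i$ with $d\leq\ell_i$ if $d\leq\ell_r$, and let $i(d)\coloneqq r$ otherwise. Statements about flags on $\Omega$ are meant for the primed flags as well.

\emph{Step 1: the construction.} We maintain a matching, a set of active cells, and a set $\Sigma$ of triples in active cells. Let $\tau$ be the restriction of $q\,d\gamma$ to $\Sigma$. Then $\tau\leq\ww$, and
\[
 \Psi\coloneqq|\tau|^{B+1}/|\ww|^B\leq|\tau|\leq Z.
\]
To \emph{keep} a union of cells is to deactivate all other cells and to remove them from $\Sigma$. Initially the matching is trivial, all cells are active, and $\Sigma=\{q>0\}$.

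We proceed in stages $g=0,1,\ldots$. Stage $g$ starts with numbers $M_g,D_g$ and flags $J^g,J'^g$, where $M_0\coloneqq m$, $D_0\coloneqq\ell_r$ and $J^0=J'^0\coloneqq\{0\}$. It produces flags $W^{g,i}$ for $1\leq i\leq r$, which equal $V$ unless we say otherwise. Put
\[
 X^g_j\coloneqq\bigcap_{g'<g}W^{g',\,i(j-g')}\qquad(j>g+\ell_0).
\]
Thus $X^0_j=V$, and $X^g_j$ decreases in $g$. These flags approximate $U$, with a precision that improves as $j$ grows.

An index $i\in\{0,\ldots,r\}$ is \emph{eligible} at stage $g$ if $D_g\leq\ell_i$. To an eligible $i$ we attach the parameters $(K,M,N)\coloneqq(K_i,k_iM_g,k_iH^g)$, for which $u=M_g/H^g$, and the \emph{input}
\begin{align}\label{e7.5}
 (X,A,J)\coloneqq\begin{cases}
 \bigl(X^g_{g+\ell_i+1},\ X^{g-\ell_i+1}_{g+\ell_i+1},\ J^{g-\ell_i+1}\bigr),&i<r,\\
 (U,V,\{0\}),&i=r.
 \end{cases}
\end{align}
The stage has three parts.
\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=*]
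\item Apply Lemma~\ref{l7.1} to the inputs of all eligible indices. In (B) and (C), the set $\Gamma_0$ and Lemma~\ref{l7.3} refer to the resulting regular system of the index under consideration.
\item Go through the eligible $i\geq1$ in decreasing order. Take $W,W'$ from Lemma~\ref{l7.3}\,(i), and put $\mathcal E\coloneqq\Gamma_0\cap\{\rk(W,W')>K^{-2}u\}$. If $\tau(\mathcal E)\leq2^{-i}|\tau|/B$, then remove $\mathcal E$ from $\Sigma$, set $W^{g,i}\coloneqq W$ and $W'^{g,i}\coloneqq W'$, and call $i$ \emph{completed}. Otherwise refine by $(X,W)$ and $(X',W')$, keep $\mathcal E$, and end the stage. We call this an \emph{increment at} $i$.
\item Suppose that $0$ is eligible and the stage has not ended. If $\ww(\Gamma_0^c)>K^{-5}|\ww|$, then refine by $X,X'$ and keep $\Gamma_0$. This is an increment at $0$. Otherwise take $W,W'$ from Lemma~\ref{l7.3}\,(ii), refine by $W'$, and put
\[
 \mathcal E\coloneqq\{W\not\perp W'\},\qquad z\coloneqq\tau(\mathcal E)/|\tau|,\qquad z'\coloneqq\ww(\mathcal E)/|\ww|.
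\]
If $z>z'+1/B$, keep $\mathcal E$. This is also an increment at $0$. If not, keep the complement of $\mathcal E$, and set $J^{g+1}\coloneqq W$, $J'^{g+1}\coloneqq W'$ and $M_{g+1}\coloneqq M_g/Q$. We call this a \emph{gain}, at the index $0$.
\end{enumerate}
Without a gain, $M_g$, $J^g$ and $J'^g$ stay the same. If the stage ends with an increment or a gain at $i$, put $D_{g+1}\coloneqq1000\ell_i$. Otherwise put $D_{g+1}\coloneqq D_g-1$. Thus $D_{g+1}\geq D_g-1$ and $D_g\geq\ell_0$. We stop after $\nu$ gains or after $G$ stages, whichever comes first.

In Steps 2--5 we show by induction that the stages can be carried out and that, at the beginning of stage $g$,
\begin{gather}
 \text{the complexity is at most }H^gQ^{D_g-1},\label{e7.6}\\
 J^g\text{ is public},\qquad J^g\perp J'^g\text{ on }\Sigma,\qquad
 \EE\,\partial(X^g_j,J^g)\leq M_g\quad(j>g+\ell_0).\label{e7.7}
\end{gather}
This is clear for $g=0$. For each stage that has been carried out, Lemmas~\ref{l7.1} and~\ref{l7.3} and \eqref{e2.4} give
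\begin{align}\label{e7.8}
 h(W^{g,i}\mid\xi)\lesssim H^gk_i^{91},\qquad\EE\,\partial(X,W^{g,i})\lesssim M_gk_i^{-9},
\end{align}
where $X$ is the input \eqref{e7.5}. If $i$ was completed, then from that moment on
\begin{align}\label{e7.9}
 \rk(W^{g,i},W'^{g,i})\leq K_i^{-2}M_g/H^g\quad\text{on }\Sigma.
\end{align}

\emph{Step 2: the inputs are systems, and $\Sigma\subset\Gamma_0$.} Let $i<r$ be eligible at stage $g$. Since $D_g\geq\ell_r-g$, we have $g\geq\ell_i$. For $g-\ell_i\leq g'\leq g$ we have $D_{g'}\leq2\ell_i<\ell_{i+1}$. So at the stages $g-\ell_i,\ldots,g-1$ the index $i+1$ was eligible and there was no increment at an index larger than $i$. Hence $i+1$ was completed at all these stages. Now $i(\ell_i+2)=i(2\ell_i+1)=i+1$, which gives $X\subset W^{g-1,i+1}$ and $A\subset W^{g-\ell_i,i+1}$. By \eqref{e7.9}, on $\Sigma$ we have
\[
 \rk(X,X')\leq QHK_{i+1}^{-2}u\leq K_i^{-10}u,\qquad
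 \rk(A,A')\leq(QH)^{\ell_i}u\leq K_i^{301}u\leq e^{K_i}u.
\]
By \eqref{e7.7} at stage $g-\ell_i+1$, we have $J\perp J'$ on $\Sigma$ and $\EE\,\partial(A,J)\leq k_iM_g$.

For $i=r$, we have $\partial(V,\{0\})=m\leq k_rM_g$. Also $K_r^{-10}u\geq mQ^{-1001\nu}H^{-G}\geq mQ^{-10^9\nu}$. This implies $m\leq e^{K_r}u$, as $K_r\geq Q^{10\nu}$, and $\rk(U,U')\leq mR^{-C_0}\leq K_r^{-10}u$ on $\Sigma$. Regularization only shrinks $X$ and $A$, so $\Sigma\subset\Gamma_0$ for every eligible index.

\emph{Step 3: the complexity.} We have $k_{i(d)}\leq Q^{10d}$. By \eqref{e7.8},
\[
 h(X^g_j\mid\xi)\leq C\sum_{g'<g}H^{g'}Q^{910(j-g')}\leq H^gQ^{910(j-g)}.
\]
For the input of an index $i<r$, this gives
\[
 h(A\mid\xi)\leq H^{g-\ell_i+1}Q^{1820\ell_i}\leq H^g/k_i,\qquad h(X\mid\xi)\leq H^gQ^{910(\ell_i+1)}.
\]
Moreover, $N/K\leq H^g/k_i$ for every $i$. So after (A) the complexity is at most $H^gQ^{D_g}$. This is at most the parameter $N$ of each eligible index, and Lemma~\ref{l7.3} applies. If the stage has no increment or gain, then \eqref{e7.6} for $g+1$ follows. After an increment or a gain at $i<r$, the complexity is $\lesssim H^gQ^{910(\ell_i+1)}$, and \eqref{e7.6} follows again. We show next that there is no increment at $r$.

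\emph{Step 4: the potential $\Psi$.} A refinement divides $\Psi$ by $4$, and a stage has at most three refinements. The removals in (B) together multiply $\Psi$ by at least $(1-1/B)^{B+1}\gtrsim1$. In a gain, $z\leq z'+1/B$ and $z'\lesssim1/K_0$, so keeping the complement of $\mathcal E$ multiplies $\Psi$ by
\[
 (1-z)^{B+1}(1-z')^{-B}\geq\tfrac12(1-2/B)^B\gtrsim1.
\]
Thus these operations cost at most a factor $C_2$ per stage, where $C_2$ is independent of $Q$.

In an increment at $i$, keeping the chosen cells multiplies $\Psi$ by at least $K_i$. Indeed, for $i\geq1$ we have $2^iB\leq K_i^{0.7}$. The set $\mathcal E$ carries a fraction at least $K_i^{-0.7}$ of $\tau$ and at most $K_i^{-0.9}$ of $\ww$, so the factor is at least $K_i^{0.2B-0.7}$. For the first kind of increment at $0$, no part of $\Sigma$ is lost, and the factor is at least $(1-K_0^{-5})^{-B}\geq e^{K_0}$. For the second kind, it is
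\[
 z\Bigl(\frac z{z'}\Bigr)^B\geq\frac1B\Bigl(1+\frac{K_0}{CB}\Bigr)^B\geq K_0^{-6}e^{K_0/(2C)}\geq K_0.
\]

Initially $\Psi\geq ZR^{-B/C_0}\geq ZQ^{-\nu/4}$. We take $Q$ so large that $C_2^G\leq Q^{\nu/4}$. Then, at every moment,
\begin{align}\label{e7.10}
 Z\geq|\tau|\geq\Psi\geq ZQ^{-\nu/2}\prod K_i,
\end{align}
where the product is over the increments made so far. In particular, $|\tau|/|\ww|\geq Q^{-\nu/2}\geq K_r^{-0.05}$. For the index $r$ in (B), it follows that
\[
 \tau(\mathcal E)\leq\ww(\mathcal E)\lesssim K_r^{-0.95}|\tau|.
\]
Hence $\tau(\mathcal E)\leq2^{-r}|\tau|/B$, and $r$ is completed whenever it is eligible.

\emph{Step 5: a gain serves all approximations.} Without a gain, \eqref{e7.7} persists because $X^{g+1}_j\subset X^g_j$. Suppose that stage $g$ ends with a gain. The new flags are public and orthogonal on $\Sigma$. With $j_0\coloneqq g+\ell_0+1$, Lemmas~\ref{l7.1} and~\ref{l7.3} give
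\[
 \EE\,\partial(X^g_{j_0},J^{g+1})\lesssim M_gk_0^{-9}.
\]
Let $j\geq j_0$. Every flag in the intersection defining $X^g_j$ also occurs in the one defining $X^g_{j+1}$, except for the $W^{g',i}$ with $1\leq i<r$ and $g'+\ell_i=j$. For such a flag, the input was $X^{g'}_{j+1}\supset X^g_{j+1}$. Apply \eqref{e2.4} and \eqref{e7.8}, and sum over $j\geq j_0$. For each $i$, only stages $g'\in[g-\ell_i,g)$ occur, each at most once, and for them $M_{g'}\leq k_iM_g$. Hence
\[
 \sum_{j\geq j_0}\EE\,\partial(X^g_{j+1},X^g_j)\lesssim M_g\sum_{i\geq1}\ell_ik_i^{-8}\lesssim M_g/k_0.
\]
By \eqref{e2.4}, $\EE\,\partial(X^g_j,J^{g+1})\leq M_g/Q$ for all $j\geq j_0$. This proves \eqref{e7.7} for $g+1$ and completes the induction.

\emph{Step 6: conclusion.} By \eqref{e7.10}, the sum of $\ell_i$ over all increments is at most $\nu/20$. An increment or a gain at $i$ gives $D_{g+1}\leq D_g-1+1001\ell_i$. If $G$ stages were carried out with fewer than $\nu$ gains, we would have
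\[
 0\leq D_G\leq10\nu-G+1001\bigl(100\nu+\nu/20\bigr)<0.
\]
So the construction stops with $M_g=mQ^{-\nu}$ for some $g\leq G$. Put $J\coloneqq J^g$ and $J'\coloneqq J'^g$. By \eqref{e7.6}, the complexity is at most $H^GQ^{1000\ell_r}\leq R^{C_0}$. All processes that we have constructed are determined by $U$ or $U'$. By \eqref{e7.7} and \eqref{e7.10},
\[
 \int_{\{J\perp J'\}}q\,d\gamma\geq|\tau|\geq R^{-1/2}Z.
\]
For large $j$, we have $X^g_j=\bigcap_{g'<g}W^{g',r}$. Therefore \eqref{e2.4}, \eqref{e7.8} and \eqref{e7.7} give
\[
 \EE\,\partial(U,J)\lesssim Gmk_r^{-9}+mQ^{-\nu}\lesssim m/R,
\]
since $Q$ is an absolute constant. The same holds on $\Omega'$.
\end{proof}

This completes the proofs of Theorems~\ref{t3.3}, \ref{t3.2} and~\ref{t3.1}.

\section{Consequences}\label{s8}
In this section, we apply the main results to the growth of partial sums, to smoothness conditions, and to weak type constants. Let $\beta<\alpha<1$ be as in Section~\ref{s3}, and put $\varepsilon\coloneqq(\alpha-\beta)/2$. Together with Bochkarev's theorem \cite{Bochkarev}, Theorem~\ref{t3.1} shows that the exponent in Problem~\ref{pr1.1} satisfies
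\[
 1/2\leq\alpha_*<1.
\]

\subsection{Growth of partial sums}
\begin{corollary}\label{c8.1}
For every $f\in L_1[0,1)$, we have $s_N(f)=o((\log N)^\alpha)$ almost everywhere.
\end{corollary}
\begin{proof}
Assume that $\|f\|_1\leq1$, so that $|E_{2^j}f|\leq2^{2^j}$. Theorem~\ref{t3.2}, applied to $2^{-j\varepsilon}E_{2^j}f$ with $m=2^j$, gives
\[
 \lambda\Bigl\{\max_{N\leq2^{2^j}}|s_N(f)|>C2^{j(\alpha-\varepsilon)}\Bigr\}\lesssim2^{-j\varepsilon}.
\]
The Borel--Cantelli lemma yields $s_N(f)=O((\log N)^{\alpha-\varepsilon})$ almost everywhere.
\end{proof}

\subsection{Convergence without the Dini condition}
\begin{corollary}\label{c8.2}
If $\|f-E_kf\|_1=O(k^{-\alpha})$, then $s_N(f)\to f$ almost everywhere. This applies in particular if the $L_1$ modulus of continuity of $f$ at $\delta$ is $O((\log(1/\delta))^{-\alpha})$ as $\delta\to0$.
\end{corollary}
\begin{proof}
Assume that $\|f\|_1\leq1$, and put $g_j\coloneqq E_{2^{j+1}}f-E_{2^j}f$. For $2^{2^j}\leq N\leq2^{2^{j+1}}$ we have $s_N(f)=E_{2^j}f+s_N(g_j)$. Theorem~\ref{t3.2}, applied to $2^{j(\alpha-\varepsilon)}g_j$ with $m=2^{j+3}$, gives
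\[
 \lambda\{s_*(g_j)>8C\,2^{-j\varepsilon}\}=O(2^{-j\varepsilon}).
\]
Hence $s_*(g_j)\to0$ almost everywhere, and $E_{2^j}f\to f$ almost everywhere by the martingale convergence theorem. Finally, $\|f-E_kf\|_1$ is at most twice the modulus of continuity at $2^{-k}$.
\end{proof}

\subsection{The weak type constant near $p=1$}
\begin{corollary}\label{c8.3}
For $1<p\leq2$ and $f\in L_p[0,1)$,
\[
 \sup_{\varrho>0}\varrho\,\lambda\{s_*(f)>\varrho\}^{1/p}\lesssim(p-1)^{-\alpha}\|f\|_p.
\]
\end{corollary}
\begin{proof}
Split $f$ at the height $\varrho$. To the part where $|f|\leq\varrho$, apply the $L_2$ bound for $s_*$ \cite{Billard,Sjolin}. To the other part, apply \eqref{e3.1} and the inequality $\log^\alpha(2+v)\lesssim(p-1)^{-\alpha}v^{p-1}$ for $v\geq1$. We obtain
\[
 \lambda\{s_*(f)>2\varrho\}\lesssim(p-1)^{-\alpha}\varrho^{-p}\|f\|_p^p,
\]
and it remains to take $p$th roots.
\end{proof}

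\end{document}
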